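\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\Kl}{Kl}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
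\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Theta functions and subconvexity for adjoint $L$-functions of cube level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F66; Secondary 11F27, 11F70, 58J51}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $\PGL_2$ over a number field whose conductor is the cube of a squarefree ideal. We prove level aspect subconvex bounds for the adjoint $L$-function of $\pi$ and for the triple product $L(\pi\otimes\pi\otimes\sigma,1/2)$ with $\sigma$ fixed and unramified. Both follow from a pointwise equidistribution theorem, with a power saving, for the mass of $\pi$. The proof expresses that mass as a period against the product of a unary and a ternary theta function, and shows that for suitable local data these two factors are nearly independent.
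\end{abstract}
\maketitle

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Overview and motivation}
Iwaniec--Sarnak \cite{IS} pointed out that a power-saving form of arithmetic quantum unique ergodicity would follow from subconvex bounds for
\[
L(\ad\pi,s)\quad\text{and}\quad L(\pi\otimes\pi\otimes\sigma,1/2)=L(\sigma,1/2)\,L(\ad\pi\otimes\sigma,1/2),
\]
where the cuspidal representation $\pi$ of $\PGL_2$ varies while $s$ and $\sigma$ stay fixed. These families are not covered by the solution of the $\GL_2$ subconvexity problem by Michel--Venkatesh \cite{MV}.

We obtain such bounds in the level aspect when the ramified components of $\pi$ are simple supercuspidal.

\begin{theorem}\label{thm:sub}
Let $F$ be a number field with adele ring $\A$ and different $\dd$. Let $\qq$ be a squarefree ideal of norm $Q$, coprime to $2\dd$. Let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A)$ of conductor $\qq^3$. Then for $\Re(s)=1/2$,
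\begin{equation}\label{eq:main-ad}
L(\ad\pi,s)\ll_s Q^{1-1/36+\eps}.
\end{equation}
If $\sigma$ is a cuspidal automorphic representation of $\PGL_2(\A)$ that is spherical at every place, then
\begin{equation}\label{eq:main-triple}
L(\pi\otimes\pi\otimes\sigma,1/2)\ll_\sigma Q^{2-1/18+\eps}.
\end{equation}
\end{theorem}

All implied constants may depend on $F$, on $\eps>0$ and on an upper bound for the archimedean conductor of $\pi$. The two $L$-functions have conductors $C=Q^4$ and $C=Q^8$, so each estimate reads $C^{1/4-1/144+\eps}$. We assume neither the Ramanujan conjecture nor that $\pi$ is holomorphic.

To our knowledge, for non-dihedral $\pi$ the only earlier improvement on the convexity bound in these families is the logarithmic saving of weak subconvexity \cite{ST}. In squarefree level, Iwaniec--Michel \cite{IM} proved a second moment estimate of convexity strength. Munshi \cite{Mu} announced a subconvex bound for holomorphic forms of prime level, in a 2017 preprint that we understand to be unpublished, and Nelson \cite{N3} reduced the triple product to the adjoint in prime level. The bounds of Khan--Young \cite{KY} and Dasaratharaman--Munshi \cite{DM} save only when $s$ is large. Mitra \cite{Mi} recently obtained the exponent $1/4-1/168$ for the symmetric square of certain tempered representations over $\mathbb{Q}$ of conductor $p^2$. He requires a non-quadratic central character, so his $L$-functions are ramified twists of the adjoint.

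\subsection{Equidistribution of mass}
Set $G:=\PGL_2$ and equip $[G]:=G(F)\backslash G(\A)$ with its invariant probability measure. Let $\varphi\in\pi$ be the unit vector obtained by translating the newvector by $\sm{\varpi_\pp}001$ at each $\pp\mid\qq$. At the infinite places we use the vectors of minimal type specified in \S\ref{sec:data}. With $K_\qq:=\prod_{\pp\mid\qq}G(\oo_\pp)$, the function
\[
\rho(g):=\int_{K_\qq}|\varphi(gk)|^2\,dk
\]
is a probability density on $[G]$. We deduce Theorem \ref{thm:sub} from the following result, in which $\htt$ is the usual height function.

\begin{theorem}\label{thm:mass}
For $\htt(g)\leq Q^{1/3}$ we have
\begin{equation}\label{eq:pointwise}
\rho(g)=1+O\big(Q^{-1/36+\eps}\htt(g)^{1/2}\big).
\end{equation}
Moreover, $\int_{[G]}|\rho-1|\ll Q^{-1/36+\eps}$.
\end{theorem}

Over $\mathbb{Q}$, the vector $\varphi$ corresponds to $f(z/N)$ for a newform $f$ of level $N^3$, and the second assertion becomes the following.

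\begin{corollary}
Let $N$ be odd and squarefree. Let $f$ be a holomorphic or Maass newform on $\Gamma_0(N^3)$ of bounded weight or eigenvalue. Push the normalized $L^2$-mass of $f$ forward to $\SL_2(\mathbb{Z})\backslash\mathbb{H}$ under $z\mapsto Nz$. The result differs from the uniform probability measure by $O(N^{-1/36+\eps})$ in total variation.
\end{corollary}

The choice of degeneracy map matters. For $z\mapsto z$, Nelson--Pitale--Saha \cite{NPS} showed that the convexity bound already gives a power saving in powerful levels. For $z\mapsto Nz$ it gives no decay, as one sees from \eqref{eq:RS} below.

\subsection{The strategy}
Suppose for simplicity that $F=\mathbb{Q}$ and $\qq=(p)$. The forms of level $p^3$ fall into $p-1$ families according to their local type. Each family has about $p^2$ members, so a sharp bound for the variance of $\rho$ over one family has the strength of convexity. We need to amplify such a bound.

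Following Nelson's approach to quantum variance \cite{N1,N4}, we use the theta correspondence to write
\[
\rho(g)-\rho(1)\approx\langle\theta h,\Phi'\rangle .
\]
Here $\Phi'\in\pi$, the function $\theta$ is a unary theta series, and $h$ is a ternary theta series depending on $g$. The amplified variance is then controlled by inner products $\langle\theta'h',\theta h\rangle$, where the primes denote a Hecke translation. We regroup these as integrals of $\theta'\bar\theta$ against $h'\bar h$. As in \cite{N2}, Poisson summation writes $\theta'\bar\theta$ as a sum over vectors $v$ in a plane lattice. The vector $v=0$ gives the main term.

The new point is local. A simple supercuspidal type is a character of the pro-$p$ stabilizer of an edge of the Bruhat--Tits tree. It is the product of two characters, one attached to each end of the edge. We arrange that $\theta$ carries one of them and $h$ the other. At the vertex attached to $h$, each $v\neq0$ contributes just an additive character modulo $p$, while the translates of $h$ are governed by Kloosterman sums. Deligne's theorem then saves $p^{1/2}$ for every primitive $v$, using no information about $h$ beyond its local type (Proposition \ref{prop:key}). Few $v$ contribute except near the cusp. Counting matrices of given determinant shows that the cusp costs at most $p^{1/3}$, which leaves a saving of $p^{1/6}$.

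\subsection{Further remarks}
Simple supercuspidal families were used by Yang \cite{Y} for standard $L$-functions, and by Miao--Zhang (see \cite[\S1.3]{Y}) for triple products in which only one factor varies. The relation between minimal vectors, mass equidistribution and subconvexity was studied for even conductor exponents by Hu--Nelson--Saha \cite{HNS}.

The argument relies on the conductor exponent being three. We make no claim for other local types or for the spectral aspect, and we do not track the dependence on $s$, $\sigma$ or $\pi_\infty$.

\subsection{Organization of this paper}
Part \ref{part:main} contains the local estimates (\S\ref{sec:local}) and derives the theorems from two global propositions (\S\ref{sec:reduction}). Part \ref{part:global} proves those propositions. The period identity is established in \S\ref{sec:identity}, the ternary theta function is estimated in \S\ref{sec:ternary}, and the correlation bound is proved in \S\ref{sec:corr}.

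\subsection{General notation and conventions}

\subsubsection{Asymptotics}
We may assume that $Q$ is large. The value of $\eps$ can vary between occurrences. A product of bounded factors over $\pp\mid\qq$ is $O(Q^\eps)$.

\subsubsection{Groups}
Set $H:=\SL_2$. Compact groups and $[H]:=H(F)\backslash H(\A)$ carry probability measures. We write
\[
n(b):=\sm1b01,\quad n'(c):=\sm10c1,\quad a(y):=\sm y001,\quad t(r):=\sm r00{1/r},\quad w:=\sm01{-1}0 .
\]
Let $\psi$ be the standard character of $\A/F$, equal to $e^{2\pi i\tr(x)}$ at the infinite places.

\subsubsection{Heights}
For $r\in F$ put $\|r\|:=\max_{\iota:F\to\mathbb{C}}|\iota(r)|^{[F:\mathbb{Q}]}$. A nonzero element of a fractional ideal $\fa$ has $\|r\|\geq\Nm\fa$, so by packing,
\begin{equation}\label{eq:count}
\#\{0\neq r\in\fa:\|r\|\leq R\}\ll R/\Nm\fa\qquad(R>0).
\end{equation}
We identify $y>0$ with the idele equal to $y^{1/[F:\mathbb{Q}]}$ at each infinite place and to $1$ elsewhere. The height $\htt(g)$ is the largest value of $|y|$ among the Iwasawa decompositions $\gamma g=n(b)a(y)k$ with $\gamma\in G(F)$. By reduction theory, points of $[G]$ and $[H]$ have representatives
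\begin{equation}\label{eq:siegel}
g=a(Y)g_1,\qquad\tau=t(\sqrt y)\tau_1,
\end{equation}
with $g_1,\tau_1$ in fixed compact sets, $Y,y\geq1$, $Y\asymp\htt(g)$ and $y\asymp\htt(\tau)$. In either space, the set $\{\htt>y\}$ has measure $O(1/y)$.

\subsubsection{Weil representations}
Let $(E,\mathsf q)$ be a quadratic space, with pairing $(x,x')=\mathsf q(x+x')-\mathsf q(x)-\mathsf q(x')$. The metaplectic double cover of $H$ acts on Schwartz functions on $E$, locally and adelically, by
\begin{gather*}
\omega(n(b))\phi(x)=\psi(b\,\mathsf q(x))\phi(x),\qquad\omega(t(r))\phi(x)\doteq|r|^{\dim E/2}\phi(rx),\\
\omega(w)\phi(x)\doteq\hat\phi(x):=\int\phi(x')\psi((x,x'))\,dx' .
\end{gather*}
The measure is self-dual, and $\doteq$ means equality up to a scalar of modulus one that depends only on the group element and its lift. We suppress lifts in expressions that do not depend on them. We use $E=M_2$ with $\mathsf q=\det$, for which these scalars are $1$, and its orthogonal decomposition $M_2=F\oplus V$ into scalar and traceless matrices. An \emph{elementary theta function} is a theta function attached to a one-dimensional space $E$.

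\part{Main ideas}\label{part:main}

\section{Local study at the ramified places}\label{sec:local}
In this section $F$ is a non-archimedean local field with integers $\oo$, maximal ideal $\pp=(\varpi)$ and residue field $\Fq$ of odd order. The character $\psi$ is unramified, and $\psi_0(r):=\psi(r/\varpi)$ is the associated character of $\Fq$. Set $K:=\GL_2(\oo)$.

\subsection{Minimal vectors}
Let $\mathfrak I:=\sm\oo\oo\pp\oo$, with radical $\mathfrak P:=\sm\pp\oo\pp\pp$, and let $I:=1+\mathfrak P$. For $u\in\oo^\times$ put
\[
\alpha:=\sm0{u/\varpi}10,\qquad\chi(1+x):=\psi(\tr(\alpha x)/\varpi)\quad(x\in\mathfrak P).
\]
Thus $\chi\sm abcd=\psi(b/\varpi+uc/\varpi^2)$. This is a character of $I$, trivial on scalars and normalized by $\alpha$.

Let $\pi$ be a generic irreducible representation of $G(F)$ of conductor $\pp^3$. Then $\pi$ is simple supercuspidal: for some $u$ it contains a nonzero vector $W$ on which $I$ acts by $\chi$ (see \cite{BH,KL}). We realize $\pi$ in its Whittaker model, with $\|W\|^2=\int|W(a(y))|^2d^\times y$ and $\oo^\times$ of volume one. Equivariance under $n(\oo)$ and $a(1+\pp)$ shows that $W$ is unique up to a scalar, and that we may normalize it to the unit vector with
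\begin{equation}\label{eq:kirillov}
W(a(y))=(q-1)^{1/2}\,1_{\varpi^{-1}+\oo}(y).
\end{equation}
Uniqueness implies $\alpha W=\pm W$. Since $I=(1+\pp)(I\cap H)$, the line $\mathbb{C}W$ is already determined by the action of $I\cap H$.

\begin{lemma}\label{lem:minimal}
The vector $W$ and the translate of the newvector by $a(\varpi)$ lie in the same irreducible $K$-submodule. Moreover,
\begin{equation}\label{eq:localRS}
\int_{F^\times}\int_K|W(a(y)k)|^2|y|^{s-1}\,dk\,d^\times y=q^{2s-2}\,\frac{1+q^{-s}}{1+q^{-1}}.
\end{equation}
\end{lemma}
\begin{proof}
Each irreducible summand of the $K$-span of $W$ contains a nonzero $\chi$-eigenvector, so there is only one summand. The translated newvector has Kirillov function $1_{\varpi^{-1}\oo^\times}$, which is a combination of $a(\oo^\times)$-translates of $W$.

If $k\in\mathfrak I^\times$, then $y\mapsto W(a(y)k)$ is supported on $|y|=q$. Otherwise $k\in n(\oo)w\mathfrak I^\times$. Since $w=-a(-\varpi/u)\alpha$, the support then lies in $|y|=q^2$. The two cases have probabilities $1/(q+1)$ and $q/(q+1)$, so the integral is $(q^{s-1}+q^{2s-1})/(q+1)$.
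\end{proof}

\subsection{A Schwartz function on $M_2$}
Define
\begin{equation}\label{eq:phi}
\phi(x):=\psi(\tr(x)/\varpi)\,1_{\alpha+\mathfrak I}(x).
\end{equation}
With respect to $M_2=F\oplus V$, this is the pure tensor with factors
\[
\phi^1(r):=\psi(2r/\varpi)1_\oo(r)\qquad\text{and}\qquad1_{\alpha+(\mathfrak I\cap V)}.
\]

\begin{lemma}\label{lem:phi}\
\begin{enumerate}[(i)]
\item We have $\phi(i_1xi_2)=\chi(i_1)\chi(i_2)\phi(x)$ for $i_1,i_2\in I$.
\item We have $\omega(t(-1/\varpi)w)\phi=q\,\chi\,1_I$.
\item The group $I\cap H$ acts on $\phi$ through $\omega$ by the character by which it acts on $a(-1/u)W$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\alpha+\mathfrak I=\alpha I$ and $\phi(\alpha i)=\chi(i)$, which gives (i).

The lattice $\mathfrak I$ has volume $1/q$ and dual $\varpi^{-1}\mathfrak P$. Also $(1,x)=\tr x$ and $(x,\alpha)=-\tr(\alpha x)$. Hence $\hat\phi$ is supported on $-\varpi^{-1}I$, and $\hat\phi(-i/\varpi)=\chi(i)/q$. This gives (ii).

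The determinant lies in $-u/\varpi+\oo$ on the support of $\phi$, and in $\varpi^{-2}(1+\pp)$ on that of $\hat\phi$. So $n(b)$ acts by $\psi(-ub/\varpi)$ for $b\in\oo$, and $n'(c)=w^{-1}n(-c)w$ acts by $\psi(-c/\varpi^2)$ for $c\in\pp$. The group $t(1+\pp)$ acts trivially. These elements generate $I\cap H$, and (iii) follows.
\end{proof}

\subsection{The ternary factor}
Let $\xi\in\Fq^\times$ be the class of $-u$, and write $V_j:=\varpi^jV(\oo)$. For $\eta\in\Fq^\times$, let $e_\eta$ be the characteristic function of
\[
\{x\in V_{-1}:\det x\in\eta/\varpi+\oo\}.
\]
Let $e_0$ be the product of $\hat e_\xi$ with the characteristic function of $\{\det x\in\oo\}$. Put $\Kl(\eta):=\sum_{\beta\in\Fq^\times}\psi_0(\beta+\eta/\beta)$.

\begin{lemma}\label{lem:orbit}\
\begin{enumerate}[(i)]
\item The average of $1_{\alpha+(\mathfrak I\cap V)}$ under conjugation by $K$ is $e_\xi/(q^2-1)$.
\item For $k=\sm abcd\in H(\oo)$,
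\[
\omega(k)e_\xi\doteq\begin{cases}e_{\xi/a^2}&\text{if }c\in\pp,\\[2pt]
e_0+q^{-1}\sum_{\eta\neq0}\Kl(\xi\eta/c^2)\,\psi_0(a\eta/c)\,e_\eta&\text{if }c\in\oo^\times.\end{cases}
\]
\item Each $\omega(k)e_\xi$ is supported on $\{\det x\in\pp^{-1}\}$, and
\[
\Big(\int_{H(\oo)}|q^{-1/2}\omega(k)e_\xi(x)|^2\,dk\Big)^{1/2}\ll\sum_{j=-1}^1q^j\,1_{V_j}(x).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $x$ lies in the support of $e_\xi$, then $\varpi x$ is not scalar modulo $\pp$, so it is $K$-conjugate to a companion matrix. Thus the $K$-orbits in that support are the fibers of the determinant. The determinant is uniformly distributed in $\xi/\varpi+\oo$, both on that support and on $\alpha+(\mathfrak I\cap V)$. The average is therefore a multiple of $e_\xi$. There are $q^2-1$ nonzero nilpotent matrices over $\Fq$, so the two sets have volumes $(q^2-1)/q$ and $1/q$. This determines the multiple.

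(ii) By (i), the function $\hat e_\xi$ is $(q^2-1)/q$ times the $K$-average of
\[
\sm abc{-a}\mapsto\psi(-b+\xi c/\varpi)\,1_\oo(a)1_{\pp^{-1}}(b)1_\oo(c).
\]
Let $x\in V_{-1}-V_0$. The average vanishes unless $\varpi x$ is nilpotent modulo $\pp$, that is, unless $\varpi\det x$ is integral, say with class $\eta\in\Fq$. In that case a random conjugate of $x$ lies in the support with probability $1/(q+1)$. Given this event, $\beta=\varpi b$ is uniform in $\Fq^\times$ and $c\equiv-\eta/\beta$. Hence $\hat e_\xi(x)=\Kl(\xi\eta)/q$, which equals $-1/q$ when $\eta=0$.

Now let $x\in V_0$, and let $P$ be the probability that a conjugate of $x$ has $c\in\pp$. The average is $P-(1-P)/(q-1)$. If $x\notin V_1$, then $x$ has at most two eigenlines modulo $\pp$, so $P\leq2/(q+1)$. We conclude that $e_0$ is invariant under dilation by $\oo^\times$, and that
\begin{equation}\label{eq:ehat}
\hat e_\xi=e_0+q^{-1}\sum_{\eta\neq0}\Kl(\xi\eta)e_\eta,\qquad e_0\ll\sum_{j=-1}^1q^j1_{V_j}.
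\end{equation}
In particular $n'(\pp)$ fixes $e_\xi$. The group $n(\oo)$ acts on $e_\eta$ by $b\mapsto\psi_0(b\eta)$. It remains to write $k=n(b/d)t(1/d)n'(c/d)$ if $c\in\pp$, and $k=n(a/c)t(-1/c)w\,n(d/c)$ otherwise.

(iii) For $x\in V_0$ only $e_0$ contributes. For $x\notin V_0$, the mean square of $\omega(k)e_\xi(x)$ is $O(1/q)$ by (ii), \eqref{eq:ehat} and Weil's bound, since the event $c\in\pp$ has probability $1/(q+1)$.
\end{proof}

\subsection{The key inequality}
Let $U$ be the span of the functions $\omega(k)e_\xi$ with $k\in H(\oo)$. We make its dual a Hilbert space by setting
\[
\|\lambda\|^2:=\int_{H(\oo)}|\lambda(\omega(k)e_\xi)|^2\,dk .
\]

\begin{proposition}\label{prop:key}
Let $v\in\oo^2$ be a row vector that is nonzero modulo $\pp$, and write $(vk)_1$ for the first coordinate of $vk$. For all $\lambda,\lambda'\in U^*$,
\[
\int_{H(\oo)}\psi_0(2(vk)_1)\,\lambda(\omega(k)e_\xi)\,\overline{\lambda'(\omega(k)e_\xi)}\,dk\ll q^{-1/2}\|\lambda\|\,\|\lambda'\|,
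\]
with an absolute implied constant.
\end{proposition}
\begin{proof}
We may assume that $q$ is large. The norm on $U^*$ is invariant, so after a left translation in $k$ we may take $v=(0,1)$. Then $(vk)_1=c$.

Consider the same integral with the weight $\psi_0(yc)$, where $y\in\Fq$. The column $(a,c)$ is uniformly distributed modulo $\pp$ over the nonzero vectors. We insert Lemma \ref{lem:orbit}(ii). For $c\neq0$ the sum over $a$ removes the cross terms, and the integral becomes
\[
\sum_{\eta\in\Fq}b_\eta(y)\,\lambda(e_\eta)\overline{\lambda'(e_\eta)},
\]
where $b_0(y)=\frac q{q^2-1}\sum_{c\neq0}\psi_0(yc)$ and, for $\eta\neq0$,
\[
b_\eta(y)=\frac1{q^2-1}\Big(\sum_{c\neq0}\psi_0(yc)\frac{\Kl(\xi\eta/c^2)^2}q+\#\{a:\eta a^2=\xi\}\Big).
\]

The Kloosterman sheaf of rank two has geometric monodromy group $\SL_2$ \cite[Thm 11.1]{Ka}. That group is connected, so it is unchanged by pulling back along $c\mapsto\xi\eta/c^2$. Hence $\Kl(\xi\eta/c^2)^2/q-1$ is the trace function of a geometrically irreducible sheaf of rank three, weight zero and bounded conductor. The same holds after multiplying by $\psi_0(yc)$. Deligne's theorem \cite{De} gives
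\[
\sum_{c\neq0}\psi_0(yc)\big(\Kl(\xi\eta/c^2)^2/q-1\big)\ll q^{1/2}\qquad\text{for every }y.
\]
For $\eta\neq0$ we thus have $b_\eta(0)\asymp q^{-1}$ and $b_\eta(2)\ll q^{-3/2}$. Also $b_0(0)\asymp1$ and $b_0(2)\ll q^{-1}$. So $b_\eta(2)\ll q^{-1/2}b_\eta(0)$ for all $\eta$. Since $\|\lambda\|^2=\sum_\eta b_\eta(0)|\lambda(e_\eta)|^2$, Cauchy--Schwarz completes the proof.
\end{proof}

\subsection{Projections of spherical vectors}
We next express $e_\xi$ in terms of unramified data. For $\eta\in\Fq$ set $R_\eta:=\int_\oo\psi_0(-\eta b)\,n(b/\varpi^2)\,db$. We have $1_{V_{-1}}\doteq q^{3/2}\omega(t(\varpi))1_{V_0}$ and $n(b)t(\varpi)=t(\varpi)n(b/\varpi^2)$, so
\begin{equation}\label{eq:e-via-R}
q^{-1/2}e_\xi\doteq q\,\omega(t(\varpi))\,R_\xi1_{V_0}.
\end{equation}
Call a vector \emph{spherical} if $n(\oo)$ and $n'(\oo)$ fix it.

\begin{lemma}\label{lem:R}
Let $v$ be a spherical vector in a genuine unitary representation of the metaplectic group. Then $q^2\|R_\xi v\|^2\leq3\|v\|^2$. If the representation is the Weil representation of a one-dimensional quadratic space, then $R_\xi v=0$.
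\end{lemma}
\begin{proof}
In the metaplectic group put $w(r):=n'(-1/r)n(r)n'(-1/r)$ and $\tilde t(r):=w(r)w(1)^{-1}$. The Steinberg relations give $w(rr')=(r,r')\tilde t(r)w(r')$, with $(\cdot,\cdot)$ the Hilbert symbol. For $r\in\oo^\times$ the element $\tilde t(r)$ fixes $v$, so
\[
\langle n(r/\varpi)v,v\rangle=\langle w(r/\varpi)v,v\rangle=(r,\varpi)\langle w(1/\varpi)v,v\rangle .
\]
This has mean zero over $r\in\oo^\times$. The $R_\eta$ are mutually orthogonal projections with sum $\int_\oo n(r/\varpi)\,dr$. Hence $\sum_\eta\|R_\eta v\|^2=\|v\|^2/q$. Conjugating by $\tilde t(\oo^\times)$ shows that the $(q-1)/2$ terms with $\eta$ in the square class of $\xi$ are equal. This proves the first claim.

For the second, we may take the quadratic form to be $zr^2$ with $z$ of valuation $0$ or $1$. In the first case $R_\xi=0$, because $zr^2$ never lies in $\varpi\xi+\pp^2$. In the second case a spherical vector is supported on $\oo$ and invariant under translation by $\pp^{-1}$, hence is zero.
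\end{proof}

\section{Reduction of the proofs of the main theorems}\label{sec:reduction}

\subsection{Global data}\label{sec:data}
We return to the number field $F$, and define a unit vector $\Phi=\otimes\Phi_v\in\pi$ and a Schwartz function $\phi=\otimes\phi_v$ on $M_2(\A)$. Write $x=\sm abcd$ and let $|x|$ be the Frobenius norm.
\begin{itemize}
\item For $\pp\mid\qq$, take $\Phi_\pp=W$ and $\phi_\pp$ as in \eqref{eq:phi}.
\item At the other finite places, take $\Phi_v$ spherical and $\phi_v=1_{M_2(\oo_v)}$.
\item For $v$ real, take $\Phi_v$ of the least nonnegative weight $\kappa$ occurring in $\pi_v$, and $\phi_v(x)=(a+d+i(b-c))^\kappa e^{-\pi|x|^2}$.
\item For $v$ complex, take $\Phi_v$ to be a highest weight vector in the minimal $\mathrm{SU}(2)$-type, of dimension $\kappa+1$, and $\phi_v(x)=a^\kappa e^{-2\pi|x|^2}$.
\end{itemize}
The vector $\varphi$ of the introduction agrees with $\Phi$ away from $\qq$. By Lemma \ref{lem:minimal} and Schur orthogonality,
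\[
\rho(g)=\int_{K_\qq}|\Phi(gk)|^2\,dk .
\]

At the places dividing $2\dd\infty$, we write $\phi$ as a sum of pure tensors with respect to $M_2=F\oplus V$. The summands belong to a fixed finite set. We extend the two factors of each summand to adelic Schwartz functions $\phi^1$ on $\A$ and $\phi^3$ on $V(\A)$. At $\pp\mid\qq$ we use
\[
\phi^1_\pp(r)=\psi(2r/\varpi)1_\oo(r),\qquad\phi^3_\pp=q^{-1/2}e_\xi,
\]
and at the remaining places we use $1_\oo$ and $1_{V(\oo)}$. Fix $g$ as in \eqref{eq:siegel} with $1\leq Y\ll Q^{1/3}$, and set
\begin{gather*}
\theta(\tau):=\sum_{r\in F}\omega(\tau)\phi^1(r),\\
h(\tau):=\sum_{x\in V(F)}\big((\omega(\tau)\phi^3)(g^{-1}xg)-(\omega(\tau)\phi^3)(x)\big).
\end{gather*}
The term $x=0$ cancels, so $h$ decays rapidly. The product $f:=\theta h$ is a function on $[H]$, invariant under $H(\oo_v)$ for finite $v\nmid2\dd\qq$. There is one such $f$ for each summand.

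The following two results are proved in Part \ref{part:global}. Inner products are taken over $[H]$.

\begin{proposition}\label{prop:identity}
There is $\Phi'\in\pi$, spherical at all finite $v\nmid\dd\qq$, such that $\int_{[H]}|\Phi'|^2\ll Q^\eps$ and
\[
\rho(g)-\rho(1)\ll Q^\eps\sum_f|\langle f,\Phi'\rangle| .
\]
\end{proposition}

\begin{proposition}\label{prop:corr}
Let $\mm$ be an integral ideal of norm $M$, coprime to $2\dd\qq$. Let $m$ be an idele that generates $\mm$ and equals $1$ at the places not dividing $\mm$. Then the right translate $t(m)f$ satisfies
\[
\langle t(m)f,f\rangle\ll(MQ)^\eps\,Y\big(M^{-5/4}+M^{1/2}Q^{-1/2}+M^{-1/2}Q^{-1/6}\big).
\]
\end{proposition}

\subsection{Amplification}
For $\mm$ as above, let $T(\mm^2)$ be $M^{-1}$ times the sum, over $\nn\mid\mm$, of the double coset operators of $t(n)$, where $n$ generates $\nn$. These self-adjoint operators satisfy the usual Hecke relations. They act on the restriction of $\Phi'$ to $[H]$ by the normalized Hecke eigenvalues $\lambda_\pi(\mm^2)$. The double coset of $t(n)$ has degree $O(\Nm\nn^{2+\eps})$.

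Put $X:=Q^{1/18}$. For $M\ll X^4$, Proposition \ref{prop:corr} gives
\begin{equation}\label{eq:hecke}
\begin{split}
\langle T(\mm^2)f,f\rangle&\ll Q^\eps Y\big(M^{-1/4}+M^{3/2}Q^{-1/2}+M^{1/2}Q^{-1/6}\big)\\
&\ll Q^\eps Y\big(M^{-1/4}+X^{-1}\big).
\end{split}
\end{equation}

We use a variant of the amplifier of Duke--Friedlander--Iwaniec \cite{DFI}. Let $\mathcal L$ be the set of primes $\fl\nmid2\dd\qq$ with $X\leq\Nm\fl\leq2X$, so that $\#\mathcal L\gg X/\log X$. For $j=1,2$ set
\[
\mathcal A_j:=\frac1{\#\mathcal L}\sum_{\fl\in\mathcal L}\operatorname{sgn}(\lambda_\pi(\fl^{2j}))\,T(\fl^{2j}).
\]
The relation $\lambda_\pi(\fl^2)^2=\lambda_\pi(\fl^4)+\lambda_\pi(\fl^2)+1$ implies $|\lambda_\pi(\fl^2)|+|\lambda_\pi(\fl^4)|\geq1/3$. So one of $\mathcal A_1,\mathcal A_2$ has eigenvalue at least $1/6$ on $\Phi'$. By Cauchy--Schwarz,
\[
|\langle f,\Phi'\rangle|^2\ll Q^\eps\big(\langle\mathcal A_1^4f,f\rangle+\langle\mathcal A_2^2f,f\rangle\big).
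\]
We expand the two operators as averages over quadruples and pairs of primes. A tuple of distinct primes gives a single operator $\pm T(\mm^2)$ with $M\asymp X^4$. The other tuples form a proportion $O(1/\#\mathcal L)$, and each gives $O(1)$ operators with $M\ll X^4$. By \eqref{eq:hecke}, the right side is $O(Q^\eps Y/X)$. Proposition \ref{prop:identity} now yields
\begin{equation}\label{eq:difference}
\rho(g)-\rho(1)\ll Q^{-1/36+\eps}\htt(g)^{1/2}\qquad\text{for }\htt(g)\leq Q^{1/3}.
\end{equation}

\subsection{Period formulas}
We use the standard estimates
\begin{equation}\label{eq:edge}
Q^{-\eps}\ll L(\ad\pi,1)\ll Q^\eps,\qquad L(\ad\pi,1+\eps)\ll Q^\eps
\end{equation}
(see \cite{HL,Li} and \cite[\S2.2]{MV}). We also use that the local exponents of $\pi$ and $\sigma$ are at most $7/64$ \cite{BB}.

Let $Z_v(s)$ be the integral \eqref{eq:localRS} formed with the unit Whittaker function of $\Phi_v$ and the maximal compact subgroup at $v$. For $v\nmid\qq$ it is proportional to $L(\pi_v\otimes\pi_v,s)/\zeta_v(2s)$, apart from a power of the local discriminant. At infinite places this is the usual calculation for minimal types (see \cite[\S17--18]{Ja}). The constant is fixed by $Z_v(1)=1$. For $\pp\mid\qq$ we have $L(\ad\pi_\pp,s)=1$, so \eqref{eq:localRS} has the same shape with an extra factor $q^{2s-2}$.

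Let $E(g,s)$ be the spherical Eisenstein series formed from $n(b)a(y)k\mapsto|y|^s$. Unfolding gives
\begin{equation}\label{eq:RS}
\int_{[G]}\rho\,E(\cdot,s)=c_F(s)\,Q^{2s-2}\,\frac{\xi_F(s)\Lambda(\ad\pi,s)}{\xi_F(2s)\Lambda(\ad\pi,1)} .
\end{equation}
Here $\xi_F$ and $\Lambda$ are the products of the local factors over all places, and $c_F$ is a nowhere vanishing entire function depending only on $F$.

Let $\varphi_\sigma$ be a spherical unit vector in $\sigma$, and let $\sigma_v$ be induced from $|.|^{\nu_v}$. The local integral at $v$ in Ichino's formula \cite{Ic} for $(\Phi,\bar\Phi,\varphi_\sigma)$ is a constant $\asymp1$ times $Z_v(1/2+\nu_v)Z_v(1/2-\nu_v)$; see \cite[Lem 3.4.2]{MV} and \cite[\S3]{NPS}. With \eqref{eq:edge}, this gives
\begin{equation}\label{eq:ichino}
L(\pi\otimes\pi\otimes\sigma,1/2)\ll_\sigma Q^{2+\eps}\Big|\int_{[G]}\rho\,\varphi_\sigma\Big|^2 .
\end{equation}

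\subsection{Proof of Theorem \ref{thm:mass}}
Since $\htt(g)^{1+\eps}\leq E(g,1+\eps)$, formulas \eqref{eq:edge} and \eqref{eq:RS} give $\int\rho\htt\ll Q^\eps$. Hence
\begin{equation}\label{eq:tail}
\int_{\htt>Q^{1/3}}(\rho+1)\htt^{1/2+\eps}\ll Q^{-1/6+O(\eps)}.
\end{equation}
We integrate \eqref{eq:difference} over $\{\htt\leq Q^{1/3}\}$ and use $\int\rho=1$ to get $\rho(1)=1+O(Q^{-1/36+\eps})$. This proves \eqref{eq:pointwise}. Combining \eqref{eq:pointwise} with \eqref{eq:tail} gives
\begin{equation}\label{eq:weighted}
\int_{[G]}|\rho-1|\htt^{1/2+\eps}\ll Q^{-1/36+O(\eps)},
\end{equation}
which contains the second assertion. \qed

\subsection{Proof of Theorem \ref{thm:sub}}
The function $\varphi_\sigma$ is bounded and has mean zero. So \eqref{eq:main-triple} follows from \eqref{eq:ichino} and \eqref{eq:weighted}.

For $|s'-s|\leq\eps/2$, the function $\xi_F(2s')E(\cdot,s')$ has mean zero and is $O_s(\htt^{1/2+\eps})$. By \eqref{eq:RS} and \eqref{eq:weighted},
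\[
\xi_F(s')L(\ad\pi,s')\ll_sQ^{1-1/36+O(\eps)}.
\]
Choose a circle about $s$, of radius at most $\eps/2$, on which $\xi_F$ has no zero. The adjoint $L$-function is holomorphic inside it \cite{GJ}, so the maximum principle gives \eqref{eq:main-ad}. \qed

\part{Global analysis of the theta functions}\label{part:global}

\section{The basic identity}\label{sec:identity}
We prove Proposition \ref{prop:identity}. The argument is a version of the seesaw identity of \cite{N1}, with attention to the ramified constants.

\subsection{The Shimizu lifting}
For $g_1,g_2\in\GL_2(\A)$ of equal determinant, set
\[
\Theta(\tau;g_1,g_2):=\sum_{\gamma\in M_2(F)}(\omega(\tau)\phi)(g_1^{-1}\gamma g_2).
\]
The space $\pi$ is stable under complex conjugation. We use Shimizu's theorem (\cite{Sh}, see also \cite{HK}) in the following form. For each $\Psi\in\pi$:
\begin{enumerate}[(a)]
\item for each $g_1$, the function $\tau\mapsto\int_{[H]}\Theta(\tau;g_1,xg_1)\overline{\Psi(xg_1)}\,dx$ is the restriction to $H(\A)$ of an element of $\pi$;
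\item the function $(g_1,g_2)\mapsto\int_{[H]}\Theta(\tau;g_1,g_2)\overline{\Psi(\tau)}\,d\tau$ is the restriction of an element of $\pi\otimes\pi$.
\end{enumerate}

Define $g_0$ to have component $a(-1/u)$ at $\pp\mid\qq$, component $a(1/\delta_v)$ at $v\mid\dd$ for a generator $\delta_v$ of $\dd_v$, and component $1$ elsewhere. Set $\Phi':=g_0\Phi$.

Let $J<H(\A)$ be the product of the groups $I\cap H$ at $\pp\mid\qq$ and the standard maximal compact subgroups at all other places. The way $\Phi$ transforms under $J$ determines it within $\pi$ up to a scalar. At a complex place, this refers to being a highest weight vector of the given type. The kernel $\Theta$ transforms under $J$ like $\bar\Phi$ in $g_1$ and like $\Phi$ in $g_2$. It transforms under $g_0Jg_0^{-1}$ like $\Phi'$ in $\tau$. At $\pp\mid\qq$ these statements are Lemma \ref{lem:phi}. At the other finite places they follow by Fourier transforming $1_{M_2(\oo_v)}$. At the infinite places they are the usual transformation laws of a harmonic polynomial times the Gaussian.

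By (a) and (b), there are therefore scalars $c(g_1)$ and $c'$ such that
\begin{align}
\int_{[H]}\Theta(\tau;g_1,xg_1)\overline{\Phi(xg_1)}\,dx&=c(g_1)\Phi'(\tau),\label{eq:lift1}\\
\int_{[H]}\Theta(\tau;g_1,g_2)\overline{\Phi'(\tau)}\,d\tau&=c'\,\overline{\Phi(g_1)}\Phi(g_2).\label{eq:lift2}
\end{align}

\subsection{The constant}
The $\psi$-Fourier coefficient of \eqref{eq:lift1} in $\tau$ picks out $\det\gamma=1$. After unfolding, it reads
\begin{equation}\label{eq:unfold}
\int_{H(\A)}(\omega(\tau)\phi)(x)\overline{\Phi(g_1x)}\,dx=c(g_1)W_{\Phi'}(\tau).
\end{equation}
We take $\tau=\tau_0$, with component $t(-1/\varpi)w$ at $\pp\mid\qq$, component $t(y_0)$ at each infinite place, and $1$ elsewhere. Here $y_0$ is a large constant. By equivariance, the left side is $\overline{\Phi(g_1)}$ times the product of the local integrals of $\omega(\tau_0)\phi_v$ against the conjugate matrix coefficient of $\Phi_v$.

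Give each $H(\oo_v)$ volume one. The factor at a finite $v\nmid\qq$ is then $1$. The factor at $\pp\mid\qq$ is $q/(q^2-1)$, by Lemma \ref{lem:phi}(ii). At an infinite place, the Gaussian in $\phi_v(y_0x)$ concentrates on the maximal compact subgroup as $y_0\to\infty$. On that subgroup, the polynomial in $\phi_v$ is a positive multiple of the matrix coefficient of $\Phi_v$. These matrix coefficients are bounded and equicontinuous as $\pi_v$ varies with bounded conductor. So for a suitable fixed $y_0$, each infinite factor has size $\asymp1$. Thus $c(g_1)=c\,\overline{\Phi(g_1)}$, where
\[
|c\,W_{\Phi'}(\tau_0)|\asymp Q^{-1}.
\]
In particular $\Phi'$ does not vanish identically on $H(\A)$.

At $\pp\mid\qq$, the element $\tau_0g_0$ has the form $a(y)\alpha$ modulo the center. So by \eqref{eq:kirillov}, the unit local Whittaker function is at most $q^{1/2}$ there. The local values at the other places have bounded product. The global normalizing factor for the Whittaker function of a unit vector is $O(Q^\eps L(\ad\pi,1)^{-1/2})$ \cite[\S2.2]{MV}. By \eqref{eq:edge} we get $W_{\Phi'}(\tau_0)\ll Q^{1/2+\eps}$, and so
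\begin{equation}\label{eq:c}
|c|\gg Q^{-3/2-\eps}.
\end{equation}

Now choose $g_1\in H(\A)g_0$ with $\Phi(g_1)\neq0$. Integrate $\Theta(\tau;g_1,xg_1)$ against $\overline{\Phi(xg_1)\Phi'(\tau)}$ in both orders, using \eqref{eq:lift1} and \eqref{eq:lift2}. Since $\int_{[H]}|\Phi(xg_1)|^2dx=\int_{[H]}|\Phi'|^2\neq0$, we obtain $c'=c$.

\subsection{Conclusion}
Put $g_1=g_2=gk$ in \eqref{eq:lift2}, average over $k\in K_\qq$, and subtract the same identity for $g=1$. Conjugation acts trivially on scalar matrices, so Lemma \ref{lem:orbit}(i) gives
\[
c\,(\rho(g)-\rho(1))=\prod_{\pp\mid\qq}\frac{q^{1/2}}{q^2-1}\cdot\sum_f\langle f,\Phi'\rangle .
\]
By \eqref{eq:c}, this is the required estimate.

Finally, $\int_{[H]}|\Phi(xg_1)|^2dx$ is a function of $\det g_1$ in the compact group $\A^\times/F^\times\A^{\times2}$, with mean one. It is invariant under the units at all finite places not dividing $\qq$. Their image has index $O(Q^\eps)$, so the function is $O(Q^\eps)$ everywhere. Taking $g_1=g_0$ bounds $\int_{[H]}|\Phi'|^2$. \qed

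\section{Mean squares of the ternary theta function}\label{sec:ternary}

\subsection{The norm}
\begin{lemma}\label{lem:norm}
The function $h$ is orthogonal to every elementary theta function, and $\|h\|^2\ll Q^\eps Y$.
\end{lemma}
\begin{proof}
Let $\phi^0$ be obtained from $\phi^3$ by replacing its component at each $\pp\mid\qq$ with $1_{V(\oo)}$. Set
\begin{align*}
\vartheta_g(\tau)&:=\sum_{x\in V(F)}(\omega(\tau)\phi^0)(g^{-1}xg),\\
\vartheta^\flat_g(\tau)&:=\sum_{a\in F}\int_\A(\omega(\tau)\phi^0)\big(g^{-1}\sm ab0{-a}g\big)\,db .
\end{align*}
The space $V$ is the sum of the line with form $-a^2$ and a hyperbolic plane. Integration along an isotropic line of that plane is an invariant functional for its Weil representation. So $\vartheta_g^\flat$ is an elementary theta function.

Put $h_0:=\vartheta_g-\vartheta_1-\vartheta_g^\flat$. All three terms are spherical at each $\pp\mid\qq$. By Lemma \ref{lem:R}, the operators $R_\xi$ annihilate $\vartheta_g^\flat$. So \eqref{eq:e-via-R} gives
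\begin{equation}\label{eq:h-via-h0}
h\doteq\Big(\prod_{\pp\mid\qq}q\,t(\varpi)R_\xi\Big)h_0 .
\end{equation}

We claim that $\|h_0\|^2\ll Y$. With $\tau$ and $g$ as in \eqref{eq:siegel}, the term $x=\sm abc{-a}$ of $\vartheta_g(\tau)$ is
\[
y^{3/4}\,\phi_1(a\sqrt y,\ b\sqrt y/Y,\ cY\sqrt y),
\]
where $\phi_1$ lies in a fixed bounded set of Schwartz functions on $\A^3$. We estimate using \eqref{eq:count}. The terms with $c\neq0$ contribute $O(1)$. The terms with $c=0$ and $x\neq0$ contribute $O(Yy^{1/4})$, and likewise $\vartheta^\flat_g\ll Yy^{1/4}$. The terms $x=0$ cancel in $h_0$, so $h_0\ll Yy^{1/4}$.

Alternatively, we may apply Poisson summation in $b$ to the terms with $c=0$. The zero frequency gives $\vartheta_g^\flat$. By \eqref{eq:count}, the other frequencies contribute $O(y^{3/4})$. Since also $\vartheta_1\ll y^{3/4}$, we have $h_0\ll y^{3/4}$. Therefore
\[
\|h_0\|^2\ll\int_1^\infty\min(y^{3/2},Y^2y^{1/2})\,\frac{dy}{y^2}\ll Y .
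\]

The bound for $\|h\|$ now follows from \eqref{eq:h-via-h0} and Lemma \ref{lem:R}. The orthogonal projection onto an irreducible space of elementary theta functions commutes with the operator in \eqref{eq:h-via-h0}. It takes $h_0$ to a vector that is spherical at each $\pp\mid\qq$. By Lemma \ref{lem:R}, it takes $h$ to zero.
\end{proof}

\subsection{The cusp}
\begin{lemma}\label{lem:cusp}
We have $\int_{[H]}|h|^2\htt^{1/2}\ll Q^{1/3+\eps}Y$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:norm} handles the region $\htt\leq Q^{2/3}$. Let $K^1$ be the standard maximal compact subgroup of $H(\A)$. In Iwasawa coordinates, the remaining region contributes at most a constant times
\begin{equation}\label{eq:cusp-int}
\sup_z\int_{y\gg Q^{2/3}}y^{1/2}\int_{K^1}\int_{\A/F}|h(n(b)t(z\sqrt y)k)|^2\,db\,dk\,\frac{dy}{y^2},
\end{equation}
where $z$ runs over a fixed compact set of ideles.

We drop $x=0$ from the two sums defining $h$ and treat them separately. The second is the case $g=1$ of the first. By Parseval in $b$, the inner double integral for the first sum is $\sum_{D\in F}B(D)^2$, where $B(D)$ is the $L^2(K^1)$-norm of the contribution from $\det x=D$.

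For $x=\sm abc{-a}$ put $\|x\|_Y:=\max(\|a\|,\|b\|/Y,Y\|c\|)$. By Minkowski's inequality and Lemma \ref{lem:orbit}(iii), there is a fixed fractional ideal $\fb$ such that $B(D)=0$ unless $D\in\qq^{-1}\fb^2$, and such that for every fixed $N$,
\begin{equation}\label{eq:BD}
B(D)\ll Q^\eps y^{3/4}\sum_{\qq\subseteq\fa\subseteq\qq^{-1}}\Nm\fa\sum_{\substack{0\neq x\in\fa\fb V(\oo)\\ \det x=D}}(1+\sqrt y\,\|x\|_Y)^{-N}.
\end{equation}

We count the $x$ in the inner sum with $\|x\|_Y\leq R$.
\begin{itemize}
\item If $bc\neq0$, then $R\gg\Nm\fa$, so there are $O(R/\Nm\fa)$ choices for $a$. Each determines $bc=-D-a^2$. The divisor bound and the unit theorem leave $O((RY/\Nm\fa)^\eps)$ choices for $(b,c)$.
\item If $bc=0$, then $-D=a^2$, so there are at most two choices for $a$. Since $x\neq0$, we have $RY\gg\Nm\fa$, and there are $O(RY/\Nm\fa)$ choices for $(b,c)$.
\end{itemize}
Moreover, every $x$ that occurs satisfies $\|x\|_Y^2\gg\|D\|$ and $\|x\|_Y\gg1/(QY)$. Summing \eqref{eq:BD} dyadically over $R\geq y^{-1/2}$, we obtain
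\[
B(D)\ll Q^\eps\,y^{1/4}\,Y_D\,(1+y\|D\|)^{-1}\Big(1+\frac{\sqrt y}{QY}\Big)^{-1},
\]
where $Y_D=Y$ if $-D$ is a square (possibly zero) and $Y_D=1$ otherwise.

Because $\qq$ is squarefree, $a^2\in\qq^{-1}\fb^2$ implies $a\in\fb$. So \eqref{eq:count} gives
\[
\sum_DB(D)^2\ll Q^\eps y^{1/2}\Big(\frac Qy+Y^2\Big)\Big(1+\frac{\sqrt y}{QY}\Big)^{-2}.
\]
Hence \eqref{eq:cusp-int} is $O(Q^\eps(Q^{1/3}+Y^2))$. This suffices because $Y\ll Q^{1/3}$.
\end{proof}

\section{The correlation estimate}\label{sec:corr}
We prove Proposition \ref{prop:corr}. Write $t:=t(m)$.

\subsection{The product of unary theta functions}
For Schwartz functions $\phi_1,\phi_2$ on $\A$, put
\[
A(x,x'):=\int_\A\phi_1(r+x/2)\,\overline{\phi_2(r-x/2)}\,\psi(2rx')\,dr .
\]
Applying $\omega(\tau)$ to both functions replaces $A(v)$ by $A(v\tau)$, as one checks on the generators $n(b)$ and $w$. We take $\phi_1=\omega(t)\phi^1$ and $\phi_2=\phi^1$. Poisson summation in $x'$ gives (cf. \cite{N2})
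\[
\theta(\tau t)\overline{\theta(\tau)}=\sum_{v\in F^2}A(v\tau),
\]
and hence
\begin{equation}\label{eq:expand}
\langle tf,f\rangle=A(0)\langle th,h\rangle+\int_{[H]}\sum_{v\neq0}A(v\tau)\,h(\tau t)\overline{h(\tau)}\,d\tau .
\end{equation}
The integral converges absolutely because $h$ decays rapidly.

At the places dividing $2\dd\infty$, the factor of $A$ is one of finitely many fixed Schwartz functions. For $\pp\mid\qq$ and $\fl\mid\mm$, the factors satisfy
\[
A_\pp(x,x')=\psi_0(2x)1_\oo(x)1_\oo(x'),\qquad|A_\fl(x,x')|=|m|_\fl^{1/2}\,1_{m^{-1}\oo}(x)1_\oo(x').
\]
The remaining factors are $1_{\oo^2}$.

\subsection{The zero vector}
The genuine $L^2$-spectrum of the metaplectic group consists of unitary Eisenstein series, elementary theta functions, and cusp forms that lift to cuspidal representations of $\PGL_2$ with the same unramified exponents \cite{GPS,Wa}. Those exponents are at most $1/4$ \cite{GJ}. Outside the elementary theta functions, spherical matrix coefficients at $t(m)$ are therefore $O(M^{-1+1/4+\eps})$. Since $A(0)\ll M^{-1/2}$, Lemma \ref{lem:norm} gives
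\begin{equation}\label{eq:zero}
A(0)\langle th,h\rangle\ll(MQ)^\eps\,YM^{-5/4}.
\end{equation}

\subsection{The nonzero vectors}
Set $K^1_\qq:=\prod_{\pp\mid\qq}H(\oo_\pp)$ and $\mathcal H(\tau):=\int_{K^1_\qq}|h(\tau k)|^2dk$. In the integral in \eqref{eq:expand}, we replace $\tau$ by $\tau k$ and average over $k\in K_\qq^1$.

For fixed $\tau$, we have $h(\tau k)=\lambda_\tau(\omega(k)(\otimes_\pp e_\xi))$ for a linear functional $\lambda_\tau$ on $\otimes_{\pp\mid\qq}U_\pp$, and $\|\lambda_\tau\|^2=\mathcal H(\tau)$. Also $h(\tau kt)=h(\tau tk)$. So for each $v$, the average over $k$ is a tensor product of local sesquilinear forms, evaluated at $(\lambda_{\tau t},\lambda_\tau)$. The form at $\pp$ vanishes unless $v\tau_\pp\in\oo^2$. It has norm $1$ if $v\tau_\pp\equiv0$ modulo $\pp$. Otherwise it has norm $O(q^{-1/2})$, by Proposition \ref{prop:key}.

Norms multiply under tensor products. The integral in \eqref{eq:expand} is therefore
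\begin{equation}\label{eq:nonzero}
\begin{split}
&\ll Q^{-1/2+\eps}\int_{[H]}\mathcal E(\tau)\,\mathcal H(\tau t)^{1/2}\mathcal H(\tau)^{1/2}\,d\tau\\
&\leq Q^{-1/2+\eps}\int_{[H]}\big(\mathcal E(\tau)+\mathcal E(\tau t^{-1})\big)\mathcal H(\tau)\,d\tau,
\end{split}
\end{equation}
where
\[
\mathcal E(\tau):=\sum_{\fe\mid\qq}\Nm\fe^{1/2}\sum_{\substack{v\neq0\\ v\tau_\pp\equiv0\ (\pp)\text{ for }\pp\mid\fe}}|A(v\tau)| .
\]

Since $\mathcal H$ is invariant under $\prod_{\fl\mid\mm}H(\oo_\fl)$, we may average $\mathcal E(\tau)$ and $\mathcal E(\tau t^{-1})$ over that group. At $\fl$, each of them requires one coordinate of $v\tau_\fl$ to lie in $m^{-1}\oo$ and the other in $\oo$. For a vector whose exact denominator is $\fl^j$, a given coordinate of a random translate is integral with probability at most $\Nm\fl^{-j}$.

Now take $\tau$ as in \eqref{eq:siegel}. By \eqref{eq:count}, for any fractional ideal $\fa$ and $R\geq1$, the number of nonzero $v\in\fa\oplus\fa$ with $\|v_1\|\leq R/\sqrt y$ and $\|v_2\|\leq R\sqrt y$ is
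\[
O\big(R^2(\Nm\fa^{-2}+y^{1/2}\Nm\fa^{-1})\big).
\]
We apply this with $\fa$ equal to $\fe\nn^{-1}$ times a fixed ideal, where $\nn\mid\mm$ is the denominator. Both averages are then
\[
\ll M^{-1/2}\sum_{\fe\mid\qq}\sum_{\nn\mid\mm}\frac{\Nm\fe^{1/2}}{\Nm\nn}\Big(\frac{\Nm\nn^2}{\Nm\fe^2}+y^{1/2}\frac{\Nm\nn}{\Nm\fe}\Big)\ll(MQ)^\eps\big(M^{1/2}+M^{-1/2}\htt(\tau)^{1/2}\big).
\]
The height is $K^1_\qq$-invariant, so after inserting this bound we may replace $\mathcal H$ by $|h|^2$. By Lemmas \ref{lem:norm} and \ref{lem:cusp}, the quantity \eqref{eq:nonzero} is
\[
\ll(MQ)^\eps\,Y\big(M^{1/2}Q^{-1/2}+M^{-1/2}Q^{-1/6}\big).
\]
Together with \eqref{eq:zero}, this proves Proposition \ref{prop:corr}. \qed

\end{document}
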